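\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\T{\mathbb{T}}
\def\dd{{\rm d}}

\title{\bf The backbone, the limiting spectrum and the longest cycle of a supercritical sparse random digraph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take an $n\times n$ matrix with independent Bernoulli$(d/n)$ entries, where $d>1$ is fixed. Sah, Sahasrabudhe and Sawhney proved that its empirical eigenvalue distribution converges to a probability measure $\mu_d$ on the complex plane. This measure replaces the circular law when the mean degree is bounded, and no formula for it is available.

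In this article we determine the Lebesgue decomposition and the support of $\mu_d$ for every $d>1$. Apart from an atom at the origin, $\mu_d$ is absolutely continuous. Its density is locally bounded off the origin, and locally bounded away from zero in the punctured open disc of radius $\sqrt d$. We also identify the atom: the length of the longest cycle in the associated random digraph, divided by $n$, converges in probability to $1-\mu_d(\{0\})$. Anastos and Frieze had shown that this limit exists when $d$ is sufficiently large.

Both results rest on the backbone decomposition of the limiting Galton--Watson tree. As the regularisation is removed, the resolvent stays positive precisely at prolific vertices, and the subcriticality of the tree conditioned on extinction controls its moments.
\end{abstract}

\section{Sparse random digraphs and Galton--Watson trees}

We begin with the objects to be studied. Fix $d>1$ and let $A_n$ be an $n\times n$ matrix with independent Bernoulli$(d/n)$ entries. Let $D_n$ be the digraph on $\{1,\dots,n\}$ which has an edge $i\to j$ when $i\ne j$ and $A_n(i,j)=1$. We are interested in the eigenvalues of $A_n$, and in the length $L_n$ of the longest directed cycle in $D_n$.

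Seen from a uniform vertex, $D_n$ converges locally, in probability, to the {\it directed Poisson Galton--Watson tree} $T$. This tree has a root $o$. Each vertex has a Poisson$(d)$ number of children attached by outgoing edges and a Poisson$(d)$ number attached by incoming edges, all these numbers being independent. The tree is unimodular, that is, it obeys the mass transport principle; see \cite{AL}.

Let $A$ be the adjacency operator of $T$. For $z\in\C$, let $\sigma_z$ be the expected spectral measure of $|A-z|$ at $\delta_o$. The {\it Brown measure} of $A$ (see \cite[Theorem 2.7]{HS}) is the unique probability measure $\mu_d$ on $\C$ which integrates $\log^+|\cdot|$ and satisfies
\begin{equation}\label{brown}
\int\log|z-\zeta|\,\mu_d(\dd\zeta)=\int\log\lambda\;\sigma_z(\dd\lambda),\qquad z\in\C.
\end{equation}
By \cite[Theorem 1.1]{SSS}, the empirical eigenvalue distribution of $A_n$ converges weakly in probability. The limit is $\mu_d$; see the discussion after that theorem, or \cite[Lemma 9]{CZ}.

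Formula \eqref{brown} does not reveal whether $\mu_d$ charges circles or other null sets, nor whether its support has gaps. We shall prove that, for every $d>1$,
\begin{equation}\label{main1}
\mu_d(\dd z)=p_d\,\delta_0(\dd z)+\rho_d(|z|)\,\dd z ,
\end{equation}
where $0<p_d<1$, and where $\rho_d$ is locally bounded on $(0,\infty)$, locally bounded away from zero on $(0,\sqrt d)$, and zero beyond $\sqrt d$. We shall also prove that, for every $d>1$,
\begin{equation}\label{main2}
L_n/n\longrightarrow 1-p_d\qquad\text{in probability.}
\end{equation}

The link between these statements is the backbone. Non-zero eigenvalues require cycles. A long cycle looks locally like a bi-infinite directed path in $T$, and every vertex of such a path is prolific in both directions.

Section \ref{history} describes earlier work and the ideas that we borrow. Section \ref{prelim} sets up the tools. Local estimates on $\mu_d$ are stated in Section \ref{local} and proved in Section \ref{proofs}. Section \ref{global} deduces \eqref{main1} and \eqref{main2}.

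\section{A brief history of sparse spectra and long cycles}\label{history}

When the mean degree tends to infinity, the rescaled spectrum of a sparse matrix follows the circular law; see Rudelson and Tikhomirov \cite{RT}. For fixed $d$, the physics literature uses the cavity method of Rogers and P\'erez Castillo \cite{RP} to predict a continuous spectrum filling the disc of radius $\sqrt d$; see the review \cite{MNR}. Bordenave, Coste and Nadakuditi \cite{BCN} and Coste \cite{C} proved that all eigenvalues but the largest have modulus at most $\sqrt d+o(1)$. The existence of the limiting law is the theorem of Sah, Sahasrabudhe and Sawhney \cite{SSS}. The spectral edge is the subject of recent work of Coste and Zhu \cite{CZ}, and we claim no novelty for the value of the outer radius. To our knowledge, absolute continuity off the origin and positivity throughout the disc had not been proved for any $d>1$. For heavy-tailed matrices, Bordenave, Caputo and Chafa\"\i\ \cite{BCC} did obtain a density, using stable laws to reduce the cavity equation to a scalar one. That reduction is not available here.

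In the undirected setting, Bordenave, Sen and Vir\'ag \cite{BSV} showed that the limiting spectral measure has a continuous part exactly when the graph is supercritical. Their proof uses invariant families of bi-infinite paths, and \eqref{main2} may be read as an exact, directed counterpart of that connection.

Paths of linear length in sparse random graphs and digraphs go back to Ajtai, Koml\'os and Szemer\'edi \cite{AKS}. Krivelevich, Lubetzky and Sudakov \cite{KLS} proved that, with high probability,
\begin{equation}\label{kls}
L_n\ge\big(1-(2+\epsilon_d)e^{-d}\big)n,\qquad\text{where }\epsilon_d\to0\text{ as }d\to\infty.
\end{equation}
Anastos and Frieze \cite{AF} proved that $L_n/n$ converges when $d$ is sufficiently large. This left open the rest of the supercritical range, which \eqref{main2} covers.

The decomposition of a supercritical branching process into prolific lines of descent, dressed with copies of the process conditioned to die out, is due to Harris and Sevast'yanov \cite{H}. Our starting point is the version of Kyprianou, P\'erez and Ren \cite{KPR} for superprocesses, in which the prolific individuals form a Poisson field. We need only the elementary analogue for Poisson trees. Backbones have been used for self-adjoint operators by Bordenave \cite{B} and by Arras and Bordenave \cite{AB}.

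We also draw on the theory of matchings. The monomer--dimer recursion is due to Heilmann and Lieb \cite{HL} and Godsil \cite{G}. Its passage to local limits follows Bordenave, Lelarge and Salez \cite{BLS}. The proof of Lemma \ref{tight} adapts the idea of reading a vertex cover off the limiting messages; compare \cite{BLS,L}. The inequality $Q\ge0$ in Lemma \ref{simplex} is Vontobel's concavity of the Bethe entropy \cite{V}.

\section{Preliminaries}\label{prelim}

\subsection{The backbone}

Call a vertex of $T$ {\it forward prolific} if an infinite directed path starts from it, and {\it backward prolific} if an infinite directed path ends at it. The vertices reachable from $o$ form a Galton--Watson tree with Poisson$(d)$ offspring, and so do those from which $o$ is reachable. The root therefore has each of the two properties with probability $\theta$, the unique positive solution of
\[
\theta=1-e^{-d\theta}.
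\]
In either direction, the prolific and the non-prolific neighbours of $o$ are counted by independent Poisson variables, with means $d\theta$ and
\begin{equation}\label{dual}
d_*:=d(1-\theta)=de^{-d\theta}<1 .
\end{equation}
The number $d_*$ is the mean offspring of the tree conditioned on extinction.

\subsection{The doubled tree}

Replace each $v\in T$ by two vertices $v^+$ and $v^-$. Join $u^+$ to $v^-$ whenever $u\to v$, and join $v^+$ to $v^-$ by an edge called a {\it rung}. The result is an undirected tree $\T$. For $t\in\R$, put $w_e=e^t$ on rungs and $w_e=1$ on the other edges. Let $H$ be the adjacency operator of $\T$ with entries $\sqrt{w_e}$.

Rooted at $o^+$ or $o^-$ with equal probabilities, $\T$ is unimodular. Its adjacency operator is therefore almost surely essentially self-adjoint \cite[Proposition 2.2]{Bnotes}. So are $H$ and the operators obtained by deleting finitely many edges, as these are bounded perturbations of it.

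Write $\langle f_v\rangle=\frac12\E(f_{o^+}+f_{o^-})$. For a symmetric edge function $\xi$ and a vertex function $\phi$, neither depending on the root, mass transport gives
\begin{equation}\label{mtp}
\Big\langle\sum_{u\sim v}\xi_{uv}(\phi_u+\phi_v)\Big\rangle=2\Big\langle\phi_v\sum_{u\sim v}\xi_{uv}\Big\rangle ,
\end{equation}
provided that the sums are absolutely integrable. Reversing the edges of $T$ preserves its law and exchanges $o^+$ with $o^-$. In particular, $H$ has the same expected spectral measure $\nu_t$ at these two vertices.

If $|z|^2=e^t$, the operator
$\left(\begin{smallmatrix}0&A-z\\(A-z)^*&0\end{smallmatrix}\right)$
is conjugate to $H$ by a diagonal unitary, because $\T$ has no cycles. Thus $\sigma_z$ is the law of $|\lambda|$ under $\nu_t$. The potential in \eqref{brown} is then radial, so $\mu_d$ is invariant under rotations. Averaging over circles gives
\begin{equation}\label{U}
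U(t):=\int\log\lambda^2\,\nu_t(\dd\lambda)=\int\max(t,\log|\zeta|^2)\,\mu_d(\dd\zeta)\ \ge\ t .
\end{equation}
Hence $\nu_t(\{0\})=0$, and $U$ is convex with right derivative
\[
F(t)=\mu_d\{\zeta:|\zeta|^2\le e^t\}.
\]
We shall approximate $U(t)$ by
\[
U(t,\eta)=\int\log(\lambda^2+\eta^2)\,\nu_t(\dd\lambda),\qquad\eta>0,
\]
which decreases to $U(t)$ as $\eta\downarrow0$. We add a subscript $d$ when the dependence on $d$ matters.

\subsection{Messages}

For $v\in\T$, let $Y_v$ be the diagonal entry of $\eta(H^2+\eta^2)^{-1}$ at $v$. For $u\sim v$, the {\it message} $Y_{u\to v}$ is the same quantity at $u$, computed after deleting the edge $uv$. These numbers lie in $(0,1/\eta]$. Spectral measures at the vertices of a tree are symmetric, so the Schur complement formula at $i\eta$ reads
\begin{equation}\label{rec}
\frac1{Y_v}=\eta+\sum_{u\sim v}w_{uv}Y_{u\to v},\qquad
\frac1{Y_{v\to u}}=\eta+\sum_{u'\sim v,\,u'\neq u}w_{u'v}Y_{u'\to v}.
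\end{equation}
Define
\begin{equation}\label{x}
m_v=\eta Y_v,\qquad
x_{uv}=w_{uv}Y_{u\to v}Y_v=\frac{w_{uv}Y_{u\to v}Y_{v\to u}}{1+w_{uv}Y_{u\to v}Y_{v\to u}} .
\end{equation}
Then $x$ is symmetric, and
\begin{equation}\label{edge}
m_v+\sum_{u\sim v}x_{uv}=1,\qquad x_{uv}(1-x_{uv})=w_{uv}Y_uY_v .
\end{equation}
Put $x_*=x_{o^+o^-}$, and set
\[
F(t,\eta)=\E x_*,\qquad M(t,\eta)=\E m_{o^+}=\int\frac{\eta^2}{\lambda^2+\eta^2}\,\nu_t(\dd\lambda).
\]

For $(t,\eta)$ in a compact subset of $\R\times(0,\infty)$, the resolvent identity bounds the derivatives of the $Y$'s by a constant. Moreover \eqref{rec} bounds $1/Y_v$ and $1/Y_{v\to u}$ by a constant times $\deg v$. Since degrees have all moments, the differentiations under $\E$ and the uses of \eqref{mtp} made below at fixed $\eta>0$ are justified. Local convergence to a tree with an essentially self-adjoint operator implies strong resolvent convergence. Thus $M_d(t,\eta)$ is continuous in $(d,t)$ for fixed $\eta>0$.

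Now write
\[
g=Y_{o^+},\qquad a=\sum_{v:\,o\to v}Y_{v^-\to o^+},\qquad b=\sum_{u:\,u\to o}Y_{u^+\to o^-}.
\]
By the branching property and reversal symmetry, $a$ and $b$ are independent, and each is a sum of a Poisson$(d)$ number of independent copies of $g$. This holds with all of them regarded as functions of $(t,\eta)$. From \eqref{rec} and \eqref{x},
\begin{equation}\label{rde}
g=\frac{\eta+b}{(\eta+a)(\eta+b)+e^t},\qquad x_*=\frac{e^t}{(\eta+a)(\eta+b)+e^t}.
\end{equation}

\subsection{A monomer--dimer system}

Let $B_n$ be the weighted graph obtained by doubling $D_n$ in the same way. For a matching $\mathcal M$ of $B_n$, let $s(\mathcal M)$ be its number of rungs, and define
\[
Z_n(t,\eta)=\sum_{\mathcal M}\eta^{2(n-|\mathcal M|)}e^{t\,s(\mathcal M)}.
\]

\begin{lemma}\label{free}
For $t\in\R$ and $\eta>0$, we have $n^{-1}\log Z_n(t,\eta)\to U(t,\eta)$ in probability. The limit is continuous in $d$, and
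\[
\partial_tU(t,\eta)=F(t,\eta),\qquad \eta\,\partial_\eta U(t,\eta)=2M(t,\eta).
\]
\end{lemma}

\begin{proof}
For a finite weighted graph $B$, let $Z(B)$ be the sum over matchings with a factor $w_e$ for each edge used and a factor $\eta$ for each unmatched vertex. The ratios $r_v(B)=Z(B-v)/Z(B)$ satisfy
\[
1/r_v(B)=\eta+\sum_{u\sim v}w_{uv}\,r_u(B-v).
\]
This is \eqref{rec} on the tree of self-avoiding paths from $v$. Under the Gibbs measure, $v$ is unmatched with probability $\eta r_v(B)$, and is matched to $u$ with probability $w_{uv}r_v(B)r_u(B-v)$. These are the quantities \eqref{x} at the root of that tree.

The path trees of $B_n$ converge locally to $\T$. By strong resolvent convergence, the Gibbs mean $M_n$ of the proportion of unmatched vertices tends to $M$ in probability. Likewise $n^{-1}\partial_t\log Z_n$, which is the Gibbs mean of $s(\mathcal M)/n$, tends to $F(t,\eta)$. Next,
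\begin{align*}
n^{-1}\log Z_n(t,\eta)&=2\log\eta+2\int_\eta^\infty(1-M_n(t,y))\frac{\dd y}{y},\\
U(t,\eta)&=2\log\eta+2\int_\eta^\infty(1-M(t,y))\frac{\dd y}{y}.
\end{align*}
Here $1-M_n(t,y)$ and $1-M(t,y)$ are at most $y^{-2}$ times the mean weighted degree. The convergence, the continuity in $d$ and the formula for $\partial_\eta U$ follow. Integrating $n^{-1}\partial_t\log Z_n\in[0,1]$ over an interval and passing to the limit gives the formula for $\partial_tU$.
\end{proof}

\subsection{Two variational identities}

Let $\Phi(x)=\log(x(1-x))$. In this subsection a prime denotes differentiation with respect to a real parameter.

\begin{lemma}\label{simplex}
Let $k\ge1$ and let $y_0,\dots,y_k$ be positive differentiable functions. Put $x_i=y_i/\sum_jy_j$ and $h_i=y_i'/y_i$, and set
\[
R=\sum_ix_i'\,\Phi(x_i),\qquad Q=\sum_ix_i'\,(\Phi(x_i))'.
\]
Then
\begin{equation}\label{Q}
Q\ge\sum_{j<l}x_jx_l(1-x_j-x_l)(h_j-h_l)^2\qquad\text{and}\qquad R^2\le kQ .
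\end{equation}
\end{lemma}

\begin{proof}
Dividing all the $y_i$ by their sum, we may assume that $\sum x_ih_i=0$ and $x_i'=x_ih_i$. Then $Q=\sum_ix_ih_i^2(1-2x_i)/(1-x_i)$. Let
\[
V_i=\frac1{1-x_i}\sum_{j<l,\ j,l\ne i}x_jx_l(h_j-h_l)^2=\sum_{j\ne i}x_jh_j^2-\frac{x_i^2h_i^2}{1-x_i}.
\]
The second expression gives
\[
\sum_ix_iV_i=\sum_ix_ih_i^2\,\frac{(1-x_i)^2-x_i^2}{1-x_i}=Q .
\]
The first expression, together with $1/(1-x_i)\ge1$, now gives the lower bound on $Q$.

The quantity $R$ is a covariance, so
\[
R=\sum_{j<l}x_jx_l(h_j-h_l)(\Phi(x_j)-\Phi(x_l)).
\]
With $s=1-x_j-x_l$, the inequality $\log(1+y)\le\sqrt y$ gives
\[
|\Phi(x_j)-\Phi(x_l)|=\left|\log\frac{1+s/x_l}{1+s/x_j}\right|\le\sqrt{\frac{s}{\min(x_j,x_l)}} .
\]
By the Cauchy--Schwarz inequality, $R^2\le Q\sum_{j<l}\max(x_j,x_l)\le kQ$.
\end{proof}

Suppose now that $t$ and $\tau=\log\eta$ are affine functions of the parameter. At $v\in\T$, apply Lemma \ref{simplex} to the list consisting of $y_0=\eta$ and the numbers $w_{uv}Y_{u\to v}$, $u\sim v$. Then $k=\deg v$, and the normalised entries are $m_v$ and the $x_{uv}$. Denote the resulting quantities by $R_v$ and $Q_v$.

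\begin{lemma}\label{identities}
With $U$, $F$ and $M$ evaluated at $(t,\eta)$,
\begin{align}
tF'+2\tau M'&=\Big\langle R_v+m_v'\log\frac{m_v}{1-m_v}\Big\rangle,\label{I}\\
U''=t'F'+2\tau'M'&=\Big\langle Q_v+\frac{(m_v')^2}{m_v(1-m_v)}\Big\rangle.\label{II}
\end{align}
\end{lemma}

\begin{proof}
Put $\phi_v=\log Y_v=\log m_v-\tau$. By \eqref{edge},
\begin{equation}\label{pot}
\log w_{uv}=\Phi(x_{uv})-\phi_u-\phi_v,\qquad\sum_{u\sim v}x_{uv}'=-m_v' .
\end{equation}
Multiply the first relation by $x'_{uv}$, sum over $u$ and apply \eqref{mtp}. As each vertex lies on exactly one rung, we get
\[
tF'=\Big\langle\sum_{u\sim v}x_{uv}'\Phi(x_{uv})+2m_v'(\log m_v-\tau)\Big\rangle .
\]
The inner sum equals $R_v-m_v'\Phi(m_v)$, and $2\log m-\Phi(m)=\log\frac m{1-m}$. This proves \eqref{I}. The first equality in \eqref{II} follows from Lemma \ref{free}. For the second, differentiate the first relation in \eqref{pot} and repeat the computation.
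\end{proof}

\section{Local regularity of the limiting law}\label{local}

The following theorem collects what we need about the radial distribution function $F$ and the potential $U$.

\begin{theorem}\label{localthm}
Let $d>1$.
\begin{itemize}
\item[(i)] The function $F$ is locally Lipschitz on $\R$, and $F'(t)\le(d+2)/t^2$ for almost every $t$.
\item[(ii)] Every $t_0<\log d$ has a neighbourhood on which $F'$ is almost everywhere bounded below by a positive constant. For $t\ge\log d$ we have $F(t)=1$.
\item[(iii)] For $t<\log d$, we have $U_{\tilde d}(t)\to U_d(t)$ as $\tilde d\to d$.
\end{itemize}
\end{theorem}

\begin{remark}
The bound $(d+2)/t^2$ says nothing about the unit circle $t=0$. Some use of branching is necessary there, since the Brown measure of the directed line $\mathbb Z$ is uniform on that circle. The backbone will supply the bound at $t=0$, as well as the lower bound in (ii) and the continuity in (iii).
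\end{remark}

\section{Proof of Theorem \ref{localthm}}\label{proofs}

We proceed through five lemmas. The first is a scaling argument, and the others concern the messages as $\eta\downarrow0$.

\begin{lemma}\label{scaling}
The function $t\mapsto U(t)+(d+2)\log|t|$ is concave on $(-\infty,0)$ and on $(0,\infty)$.
\end{lemma}

\begin{proof}
Fix a sign and a number $K>0$, and take $(t,\tau)=(\pm\beta,-K\beta)$ with parameter $\beta>0$. The left-hand side of \eqref{I} is then $\beta U''$. We have $m(1-m)\log^2\frac m{1-m}\le1$, since with $y=\frac12\log\frac m{1-m}$ this expression equals $y^2/\cosh^2y$. Together with $R_v^2\le Q_v\deg v$, this gives
\[
\Big|R_v+m_v'\log\frac{m_v}{1-m_v}\Big|\le(\deg v+1)^{1/2}\Big(Q_v+\frac{(m_v')^2}{m_v(1-m_v)}\Big)^{1/2}.
\]
Now $\langle\deg v\rangle=d+1$, so the Cauchy--Schwarz inequality and \eqref{II} yield $\beta U''\le\sqrt{(d+2)U''}$. In other words $U''\le(d+2)/\beta^2$. Thus $U(\pm\beta,e^{-K\beta})+(d+2)\log\beta$ is concave in $\beta$. Let $K\to\infty$.
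\end{proof}

\begin{lemma}\label{tight}
Suppose that $(d_j,t_j,\eta_j)\to(d_0,t_0,0)$, with $d_0>1$, $t_0\in\R$ and $\eta_j>0$. Then the corresponding laws of $g$ are tight on $[0,\infty)$.
\end{lemma}

\begin{proof}
The function $M$ is increasing in $\eta$ and continuous in $(d,t)$. Hence
\[
\limsup_jM_{d_j}(t_j,\eta_j)\le\inf_{\eta>0}M_{d_0}(t_0,\eta)=\nu_{t_0}(\{0\})=0 .
\]
Mark $\T$ with the messages and the $Y_v$, regarded as elements of $[0,\infty]$, and with the $x_{uv}$ and $m_v$. Every subsequence has a further subsequence along which the marked trees converge in law. The limit is unimodular. It satisfies \eqref{rec} with $\eta=0$ and the conventions $1/0=\infty$ and $1/\infty=0$. It has $m_v=0$, and so $\sum_{u\sim v}x_{uv}=1$, at every vertex. We must show that $g<\infty$ almost surely in this limit.

Give a message the level $\ell_{u\to v}=-1$, $0$ or $1$ according as it is zero, positive and finite, or infinite. At each $v$, list the levels of the incoming messages and append one extra entry $-1$. Let $\psi_v$ be the sum of the two largest entries of the list.

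For $u\sim v$, by \eqref{rec}, the largest entry remaining after $\ell_{u\to v}$ is removed equals $-\ell_{v\to u}$. Consequently
\[
\psi_v\ge\ell_{u\to v}-\ell_{v\to u},\qquad\text{with equality if }\ \ell_{u\to v}+\ell_{v\to u}\ge0 .
\]
So $\psi_u+\psi_v\ge0$ on every edge, with equality unless $\ell_{u\to v}+\ell_{v\to u}<0$. In the latter case one of the two messages is zero and the other is finite, so that $x_{uv}=0$ by \eqref{x}. Therefore $x_{uv}(\psi_u+\psi_v)=0$ on every edge, and \eqref{mtp} gives
\[
\E(\psi_{o^+}+\psi_{o^-})=2\Big\langle\psi_v\sum_{u\sim v}x_{uv}\Big\rangle=0 .
\]
Since $o^+o^-$ is an edge, the variable $\psi_{o^+}+\psi_{o^-}$ is non-negative. It therefore vanishes almost surely.

In the limit, the terms of $a$ and $b$ are still independent copies of $g$. If $\P(g=\infty)>0$, then with positive probability both $a$ and $b$ have two infinite terms. On this event $\psi_{o^+}+\psi_{o^-}=4$, a contradiction.
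\end{proof}

For the next three lemmas, fix $d_0>1$ and $t_0<\log d_0$. Let $\theta$ and $d_*$ be the backbone parameters belonging to $d_0$, and use \eqref{dual} to fix $q\in(d_*,1)$. We say that a statement holds {\it near} $(d_0,t_0)$ if it holds for all $(d,t,\eta)$ with $\eta>0$ in some neighbourhood of $(d_0,t_0,0)$. The letters $c$ and $C$ stand for positive constants which are uniform over that neighbourhood.

\begin{lemma}\label{backbone}
In any limiting marked tree as in the preceding proof, $g>0$ if and only if the root is backward prolific, almost surely. Consequently there is an interval $I=[1/\Lambda,\Lambda]$ such that, near $(d_0,t_0)$,
\begin{equation}\label{bb}
\P(g\in I)\ge\theta/2\qquad\text{and}\qquad d\,\P(a<1/\Lambda)\le q .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{tight} and \eqref{rde}, the limit satisfies $g=b/(ab+e^{t_0})$ with $a$ and $b$ finite. Thus $g>0$ exactly when some in-neighbour of the root sends a positive message. On iterating, we see that $g>0$ forces the root to be backward prolific. We also see that $p=\P(g>0)$ solves $p=1-e^{-d_0p}$, so that $p\in\{0,\theta\}$. For the first assertion it remains to exclude $p=0$.

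Choose $\max(1,e^{t_0})<\kappa_1<\kappa<d_0$ and let $\varepsilon>0$ be small. For large $j$, on the event $\{\eta_j+a\le\varepsilon\}$, \eqref{rde} gives $g\ge b/(\varepsilon b+\kappa_1)$. We claim that on this event
\[
1-e^{-g}\ge(1-e^{-b})/\kappa .
\]
If $b\le(\kappa-\kappa_1)/\varepsilon$, then $g\ge b/\kappa$ and the claim follows by concavity. Otherwise $g\ge(\kappa-\kappa_1)/(\varepsilon\kappa)$, and $1-e^{-g}\ge1/\kappa$ for small enough $\varepsilon$. Since $a$ and $b$ are independent, the positive numbers $\varphi_j=\E(1-e^{-g})$ satisfy
\[
\varphi_j\ge\kappa^{-1}\,\P(\eta_j+a\le\varepsilon)\,(1-e^{-d_j\varphi_j}).
\]
If $p=0$, then $\varphi_j\to0$ and the probability on the right tends to $1$. Dividing by $\varphi_j$ gives $1\ge d_0/\kappa$, which is false. Hence $p=\theta$.

Now let $\delta>0$. There is $\Lambda$ such that $\P(1/\Lambda\le g\le\Lambda)\ge\theta-\delta$ near $(d_0,t_0)$. Indeed, otherwise there would be a sequence of parameters, with $\Lambda_j\to\infty$, having a limit in which $\P(0<g<\infty)\le\theta-\delta$. The number of terms of $a$ which lie in $I$ is Poisson with mean $d\,\P(g\in I)$. Therefore
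\[
d\,\P(a<1/\Lambda)\le de^{-d(\theta-\delta)} .
\]
For small $\delta$ and $d$ close to $d_0$, the right-hand side is close to $d_*<q$.
\end{proof}

The inequality $d_*<1$ now turns tightness into moment bounds.

\begin{lemma}\label{moments}
There is $\gamma\in(0,1]$ such that $\E g^\gamma\le C$ near $(d_0,t_0)$. If $t_0=0$, then $\E g^2\le C$ near $(d_0,t_0)$.
\end{lemma}

\begin{proof}
By \eqref{rde}, $g\le\min\{1/a,\ e^{-t}(\eta+b)\}$. Use the first bound when $a\ge1/\Lambda$ and the second otherwise. For $\gamma\le1$, independence, subadditivity and \eqref{bb} give
\[
\E g^\gamma\le\Lambda^\gamma+e^{-\gamma t}\big(\eta^\gamma+q\,\E g^\gamma\big).
\]
All moments are finite, because $g\le1/\eta$. So any $\gamma\in(0,1]$ with $qe^{-\gamma t_0}<1$ will do.

If $t_0=0$ we may take $\gamma=1$. Since $\E(\eta+b)^2=d\,\E g^2+(\eta+d\,\E g)^2$, the same splitting then gives $\E g^2\le\Lambda^2+e^{-2t}(q\,\E g^2+C)$. The second claim follows.
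\end{proof}

From here on we differentiate in $t$ with $\eta$ fixed. Write
\[
\chi=\partial_tF(t,\eta),\qquad h=\partial_t\log g,\qquad W(y)=\frac y{(1+y)^3}.
\]
By \eqref{II} and reversal symmetry, $\chi\ge\E Q_{o^+}$.

\begin{lemma}\label{poincare}
Near $(d_0,t_0)$ there is a deterministic number $h_0\in[\frac12,1]$, depending on $(d,t,\eta)$, such that
\[
\E\big[W(g)(h-h_0)^2\big]\le C\chi .
\]
\end{lemma}

\begin{proof}
Consider the event that $o$ has exactly two out-neighbours and one in-neighbour. Its probability is bounded below. Given this event, the three messages and their logarithmic derivatives are independent copies $(g_i,h_i)$ of $(g,h)$, where $i=3$ refers to the in-neighbour.

The list at $o^+$ is $\eta,\ g_1,\ g_2,\ e^t/(\eta+g_3)$. Its logarithmic derivatives are
\[
0,\quad h_1,\quad h_2,\quad 1-\lambda(g_3)h_3,\qquad\text{where }\lambda(y)=\frac y{\eta+y}\in[0,1].
\]
If $g_2,g_3\in I$, the product of the last three normalised entries is at least $cW(g_1)$. Keeping two of the terms in \eqref{Q} and using \eqref{bb}, we obtain
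\begin{equation}\label{three}
\E\Big[W(g_1)\big\{(h_1-h_2)^2+(h_2-1+\lambda(g_3)h_3)^2\big\}\,\Big|\,g_2,g_3\in I\Big]\le C\chi .
\end{equation}
Put $\bar h=\E[h\mid g\in I]$ and $\bar\lambda=\E[\lambda(g)\mid g\in I]$. Jensen's inequality, applied to the first term of \eqref{three}, gives
\[
\E\big[W(g)(h-\bar h)^2\big]\le C\chi,\qquad\text{and hence}\qquad\E\big[(h-\bar h)^2\mid g\in I\big]\le C\chi .
\]
As $\E W(g)\ge c$, the second term gives $|\bar h-1+\E[\lambda(g)h\mid g\in I]|\le C\sqrt\chi$. These estimates together show that $|(1+\bar\lambda)\bar h-1|\le C\sqrt\chi$. Since $W\le1$, the lemma holds with $h_0=1/(1+\bar\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{localthm}]
We apply the lemmas with $d_0=d$.

(i) The convexity of $U$ and Lemma \ref{scaling} show that $F$ is locally Lipschitz on $\R\setminus\{0\}$, with the stated bound. It remains to treat $t_0=0$. By \eqref{rde},
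\[
\partial_tx_*=x_*(1-x_*)\Big(1-\frac{\partial_ta}{\eta+a}-\frac{\partial_tb}{\eta+b}\Big).
\]
If $a=\sum g_i$, then $\partial_ta=\sum g_ih_i$, and
\[
x_*(1-x_*)\frac{g_i}{\eta+a}\le\min\{1,\ e^{-t}g_i(\eta+b)\}.
\]
Near $(d,0)$, Lemma \ref{moments} bounds $\E b$. So the average of the right-hand side over $b$ is at most $Cg_i/(1+g_i)$. The same argument applies with $a$ and $b$ exchanged. Hence
\begin{align*}
\chi&\le1+C\,\E\frac{g|h|}{1+g}\\
&\le C+C\,\E\big[W(g)(h-h_0)^2\big]^{1/2}\,\E\big[g(1+g)\big]^{1/2}\le C(1+\sqrt\chi),
\end{align*}
by Lemmas \ref{moments} and \ref{poincare}. As $\chi$ is finite, $\partial_t^2U(t,\eta)=\chi\le C$ near $(d,0)$. Letting $\eta\downarrow0$, we find that $U(t)-Ct^2/2$ is concave around $0$. Thus $F$ is Lipschitz there as well.

(ii) Let $t_0<\log d$. Consider the event that $o$ has no out-neighbour and exactly one in-neighbour, whose message $g_1$ lies in $I$. Near $(d,t_0)$ this event has probability at least $c$. On it, $g=1/(\eta+e^t/(\eta+g_1))$, so both $W(g)$ and $W(g_1)$ are at least $c$. Moreover, since $\lambda(g_1)h_0\le1$,
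\[
h=-x_*(1-\lambda(g_1)h_1)\le|h_1-h_0| .
\]
It follows that $\frac12\le h_0\le|h-h_0|+|h_1-h_0|$ on this event. Squaring and using Lemma \ref{poincare} gives $\chi\ge c$. Letting $\eta\downarrow0$, we find that $U(t)-ct^2/2$ is convex around $t_0$, which is the first claim.

If $t>\log d$, then \eqref{rde} gives $\E g\le e^{-t}(\eta+d\,\E g)$, so that $\E g\le\eta/(e^t-d)$. Hence
\[
1-F(t,\eta)\le e^{-t}(\eta+d\,\E g)^2\longrightarrow0\qquad\text{as }\eta\downarrow0 .
\]
So $U$ has slope $1$ on $(\log d,\infty)$, and $F=1$ on $[\log d,\infty)$.

(iii) Since $\eta g\le1$, Lemma \ref{moments} gives $M=\E(\eta g)\le\eta^\gamma\E g^\gamma\le C\eta^\gamma$ near $(d,t)$. By Lemma \ref{free},
\[
0\le U_{\tilde d}(t,\eta)-U_{\tilde d}(t)=2\int_0^\eta M_{\tilde d}(t,y)\frac{\dd y}y\le C\eta^\gamma
\]
for small $\eta$, uniformly for $\tilde d$ close to $d$. So $\tilde d\mapsto U_{\tilde d}(t)$ is a uniform limit of continuous functions on a neighbourhood of $d$.
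\end{proof}

\section{Global decomposition and the longest cycle}\label{global}

The local estimates combine to give the first of our two main results.

\begin{cor}\label{lebesgue}
For every $d>1$,
\[
\mu_d(\dd z)=p_d\,\delta_0(\dd z)+\rho_d(|z|)\,\dd z,\qquad 1-\theta^2\le p_d<1,
\]
where $\dd z$ is Lebesgue measure on $\C$. The density has a version which is locally bounded on $(0,\infty)$, locally bounded away from zero on $(0,\sqrt d)$ and zero on $(\sqrt d,\infty)$, and which satisfies
\[
\rho_d(r)\le\frac{d+2}{4\pi r^2\log^2r},\qquad r\ne1.
\]
In particular, the support of $\mu_d$ is the closed disc of radius $\sqrt d$.
\end{cor}

\begin{proof}
The measure $\mu_d$ is invariant under rotations and gives mass $F(\log r^2)$ to the closed disc of radius $r$. So Theorem \ref{localthm} gives the decomposition, with $p_d=\lim_{t\to-\infty}F(t)$ and $\rho_d(r)=F'(\log r^2)/(\pi r^2)$. It also gives the stated properties of $\rho_d$, and these imply $p_d<1$.

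For $t<\log d$, \eqref{rde} and Lemma \ref{backbone} show that every limit point of $F(t,\eta)$ as $\eta\downarrow0$ is at least the limiting value of $\P(ab=0)$, namely $1-\theta^2$. Derivatives of convex functions converge wherever the limit is differentiable, so $F(t,\eta)\to F(t)$. Hence $p_d\ge1-\theta^2$.
\end{proof}

The second main result identifies the atom. Its proof builds many long paths at a slightly smaller mean degree and joins them with the remaining edges. Part (iii) of Theorem \ref{localthm} ensures that little is lost in lowering the mean degree.

\begin{theorem}\label{cycle}
Let $d>1$. Each of the following quantities, divided by $n$, converges in probability to $1-p_d$:
\begin{itemize}
\item[(a)] the length $L_n$ of the longest directed cycle in $D_n$;
\item[(b)] the length of the longest directed path in $D_n$;
\item[(c)] the largest number of vertices covered by disjoint directed cycles of $D_n$;
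\item[(d)] the number of non-zero eigenvalues of $A_n$, counted with algebraic multiplicity.
\end{itemize}
\end{theorem}

\begin{proof}
Since $U_d$ is convex with derivative $F$,
\begin{equation}\label{slope}
U_d(t)/t\longrightarrow p_d\qquad\text{as }t\to-\infty .
\end{equation}

{\it Upper bound in (a), (b) and (c).} Take a directed path, or a family of disjoint directed cycles, covering $\ell$ vertices. Its edges, together with the rungs of the other $n-\ell$ vertices, form a matching of $B_n$ which leaves at most two vertices unmatched. For $\eta<1$ we thus have $Z_n(t,\eta)\ge\eta^2e^{t(n-\ell)}$. When $t<0$, Lemma \ref{free} gives
\[
\ell/n\le1-U_d(t,\eta)/t+o(1)
\]
in probability. Let $\eta\downarrow0$ and then $t\to-\infty$, and use \eqref{slope}.

\medskip

{\it Lower bound in (a), (b) and (c).} It is enough to treat $L_n$. For $t<0$ put
\[
\alpha=1-\frac{U_d(t)-d-3}{t}.
\]
By \eqref{slope}, we may fix $t$ so that $\alpha$ is positive and as close to $1-p_d$ as we wish. By Theorem \ref{localthm}(iii), we may then fix $\tilde d\in(1,d)$ with $U_{\tilde d}(t)\ge U_d(t)-1$. We can arrange that $D_n$ contains two independent random digraphs $D^{(1)}$ and $D^{(2)}$, with edge probabilities $\tilde d/n$ and $(d-\tilde d)/n$.

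Let $\eta\in(0,1)$ and apply Lemma \ref{free} to $D^{(1)}$. With high probability,
\[
\log Z_n(t,\eta)\ge n\big(U_{\tilde d}(t,\eta)-1\big)\ge n\big(U_d(t)-2\big).
\]
With high probability the doubled graph also has at most $(d+1)n$ edges, and hence at most $e^{(d+1)n}$ matchings. One of them therefore satisfies
\[
2(n-|\mathcal M|)\log\eta+t\,s(\mathcal M)\ge n\big(U_d(t)-d-3\big).
\]
Both terms on the left are non-positive, so
\[
n-s(\mathcal M)\ge\alpha n,\qquad n-|\mathcal M|\le\frac{d+3-U_d(t)}{2|\log\eta|}\,n .
\]
Given $\varepsilon>0$, choose $\eta$ so small that $n-|\mathcal M|\le\varepsilon n$.

Consider the $n-s(\mathcal M)$ vertices whose rungs are not in $\mathcal M$. On them, the other edges of $\mathcal M$ define a subgraph of $D^{(1)}$ with all in-degrees and out-degrees at most one. Its components are cycles and exactly $n-|\mathcal M|$ paths, where a single vertex counts as a path. At most $\varepsilon n$ of the cycles are longer than $1/\varepsilon$, and the expected number of cycles of length at most $1/\varepsilon$ in $D^{(1)}$ is bounded. So with high probability there are at most $3\varepsilon n$ components.

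Fix a large integer $k$ and take $\varepsilon=k^{-6}/3$. Cut each component into paths with $k^3$ vertices, discarding fewer than $k^3$ vertices from each. With high probability we obtain
\[
N=\lfloor(\alpha-k^{-3})n/k^3\rfloor
\]
disjoint paths $P_1,\dots,P_N$, determined by $D^{(1)}$. For $i\neq j$, draw an auxiliary edge $i\to j$ if $D^{(2)}$ has an edge from one of the last $k^2$ vertices of $P_i$ to one of the first $k^2$ vertices of $P_j$. Given $D^{(1)}$, these auxiliary edges are independent, each with probability $(1+o(1))(d-\tilde d)k^4/n$. The auxiliary digraph thus has asymptotic mean degree $(d-\tilde d)(\alpha-k^{-3})k$, which tends to infinity with $k$.

By \eqref{kls}, with high probability it contains a cycle through at least $(1-\delta_k)N$ vertices, where $\delta_k\to0$ as $k\to\infty$. Following the corresponding paths and connecting edges gives a directed cycle in $D_n$ of length at least $(1-\delta_k)N(k^3-2k^2)$. As $k$ is arbitrary, $L_n\ge(\alpha-o(1))n$ in probability. This proves the lower bound.

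\medskip

{\it Proof for (d).} The set $\C\setminus\{0\}$ is open and has $\mu_d$-measure $1-p_d$. The lower bound therefore follows from the convergence theorem of \cite{SSS}. Conversely, suppose that $A_n$ has exactly $j$ non-zero eigenvalues. Their product is the sum of the principal $j\times j$ minors, so one of these minors is non-zero. A non-zero term in its expansion is a family of disjoint cycles and loops covering $j$ vertices. The expected number of loops is $d$, so the upper bound follows from (c).
\end{proof}

\begin{remark}
The convergence theorem of \cite{SSS} is used only in (d) and in interpreting $\mu_d$ as a limit of spectra. Our arguments give no closed formula for $p_d$ or $\rho_d$, and they do not show that $\rho_d$ is continuous.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi. The longest path in a random graph. {\it Combinatorica} 1 (1981).

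\bibitem{AL} D. Aldous and R. Lyons. Processes on unimodular random networks. {\it Electron. J. Probab.} 12 (2007).

\bibitem{AF} M. Anastos and A. Frieze. A scaling limit for the length of the longest cycle in a sparse random digraph. {\it Random Structures Algorithms} 60 (2022).

\bibitem{AB} A. Arras and C. Bordenave. Existence of absolutely continuous spectrum for Galton--Watson random trees. arXiv:2105.10177.

\bibitem{B} C. Bordenave. On quantum percolation in finite regular graphs. arXiv:1409.2000.

\bibitem{Bnotes} C. Bordenave. {\it Spectrum of random graphs}. Lecture notes, 2016.

\bibitem{BCC} C. Bordenave, P. Caputo and D. Chafa\"\i. Spectrum of non-Hermitian heavy tailed random matrices. {\it Comm. Math. Phys.} 307 (2011).

\bibitem{BCN} C. Bordenave, S. Coste and R. R. Nadakuditi. Detection thresholds in very sparse matrix completion. {\it Found. Comput. Math.} 23 (2023).

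\bibitem{BLS} C. Bordenave, M. Lelarge and J. Salez. Matchings on infinite graphs. {\it Probab. Theory Related Fields} 157 (2013).

\bibitem{BSV} C. Bordenave, A. Sen and B. Vir\'ag. Mean quantum percolation. arXiv:1308.3755.

\bibitem{C} S. Coste. Sparse matrices: convergence of the characteristic polynomial seen from infinity. {\it Electron. J. Probab.} 28 (2023).

\bibitem{CZ} S. Coste and Y. Zhu. The spectral edge of sparse directed Erd\H{o}s--R\'enyi graphs. arXiv:2609.18369.

\bibitem{G} C. D. Godsil. Matchings and walks in graphs. {\it J. Graph Theory} 5 (1981).

\bibitem{HS} U. Haagerup and H. Schultz. Brown measures of unbounded operators affiliated with a finite von Neumann algebra. {\it Math. Scand.} 100 (2007).

\bibitem{H} T. E. Harris. {\it The Theory of Branching Processes}. Springer, 1963.

\bibitem{HL} O. J. Heilmann and E. H. Lieb. Theory of monomer-dimer systems. {\it Comm. Math. Phys.} 25 (1972).

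\bibitem{KLS} M. Krivelevich, E. Lubetzky and B. Sudakov. Longest cycles in sparse random digraphs. {\it Random Structures Algorithms} 43 (2013).

\bibitem{KPR} A. E. Kyprianou, J.-L. P\'erez and Y.-X. Ren. The backbone decomposition for spatially dependent supercritical superprocesses. arXiv preprint, 2013.

\bibitem{L} M. Lelarge. Loopy annealing belief propagation for vertex cover and matching: convergence, LP relaxation, correctness and Bethe approximation. arXiv preprint, 2014.

\bibitem{MNR} F. L. Metz, I. Neri and T. Rogers. Spectral theory of sparse non-Hermitian random matrices. {\it J. Phys. A} 52 (2019).

\bibitem{RP} T. Rogers and I. P\'erez Castillo. Cavity approach to the spectral density of non-Hermitian sparse matrices. {\it Phys. Rev. E} 79 (2009).

\bibitem{RT} M. Rudelson and K. Tikhomirov. The sparse circular law under minimal assumptions. {\it Geom. Funct. Anal.} 29 (2019).

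\bibitem{SSS} A. Sah, J. Sahasrabudhe and M. Sawhney. The limiting spectral law for sparse iid matrices. arXiv:2310.17635.

\bibitem{V} P. O. Vontobel. The Bethe permanent of a nonnegative matrix. {\it IEEE Trans. Inform. Theory} 59 (2013).

\end{thebibliography}

\end{document}
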